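\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\p{\partial}
\def\e{\varepsilon}
\def\O{\Omega}
\def\wk{{\rm wk}}
\def\st{{\rm st}}
\def\dt{{\rm det}}
\def\son{{\rm son}}
\def\CC{\mathcal{C}}
\def\KK{\mathcal{K}}
\def\OO{\mathcal{O}}

\begin{document}

\title[Bow Shocks of Weak Type]{Bow Shocks of Weak Type for Two Dimensional\\ Steady Euler Flows Past a Given Convex Body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Detached shocks which approach the weak oblique shock at infinity are constructed for the steady full Euler system ahead of a prescribed symmetric convex body. The incoming Mach number is any number larger than one, and the asymptotic angle of the body is any angle between the sonic and the detachment angle. If the body has a convex nose followed by a slowly bending shoulder, then there is such a shock. It is strictly convex and the flow behind it is subsonic. The stand-off distance is found as part of the solution, and it is located at the scale where the inclination of the body crosses the detachment angle. For general convex bodies, either a shock of weak type exists or there are subsonic bow shock flows whose maximal Mach numbers approach one.
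\end{abstract}

\maketitle

\section{Introduction and Main Results}

The shock which stands ahead of a blunt body in a supersonic stream is a classical object of gas dynamics. For a sharp wedge whose half-angle is below the detachment angle, the shock polar gives two attached shocks, a weak one and a strong one. The weak one is the one normally observed \cite{CF}, and for potential flow Elling and Liu \cite{EL} showed that it arises from an unsteady motion. Attached transonic shocks of the Euler system were studied under small perturbations in \cite{YZ,CCF}, and their uniqueness was considered in \cite{FLY}. Much less is known when the shock is detached. Detached shocks for potential flow in a bounded domain were obtained in \cite{CCJ}. Bae and Xiang \cite{BX1} constructed global ones for potential flow past a convex blunt body at large Mach numbers, and in \cite{BX2} they posed the detached shock problem for the full Euler system as open. The shocks of \cite{BX1} tend to the \emph{strong} oblique shock at infinity, and their distance from the body is a datum which can be chosen freely.

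In this paper we treat the other branch. The body and the incoming flow are given, the shock must tend to the \emph{weak} oblique shock, and the stand-off distance is unknown. Such a shock runs through the whole strong branch of the polar and past the detachment point, where the shock condition ceases to be an oblique condition for the flow angle. It also generates vorticity, and the flow has a stagnation point at the nose. Bow shocks of weak type are also the subject of a recent preprint of Elling \cite{E}. We have not had access to its text, so we cannot compare results with it, and nothing from it is used here.

Steady flows of a polytropic gas with $\gamma>1$ satisfy
\begin{equation}\label{euler}
\operatorname{div}(\rho\mathbf u)=0,\qquad \operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,\qquad \operatorname{div}(\rho B\mathbf u)=0,
\end{equation}
where $z=(x,y)\in\R^2$, $\mathbf u=q(\cos\theta,\sin\theta)$ and $B=\frac{q^2}2+\frac{\gamma p}{(\gamma-1)\rho}$. Write $S=p\rho^{-\gamma}$ and $M=q/\sqrt{\gamma p/\rho}$. The incoming state is constant, with density $\rho_\infty$, pressure $p_\infty$, velocity $(u_\infty,0)$ and Mach number $M_\infty>1$.

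Behind a shock $x=f(y)$ of slope $s=f'(y)$, where $s^2<M_\infty^2-1$, the Rankine--Hugoniot and entropy conditions give $B=B_\infty$ and $(p,\theta,S)=(P(s),T(s),\Sigma(s))$. Here
\[
\frac{P(s)}{p_\infty}=1+\frac{2\gamma}{\gamma+1}\Big(\frac{M_\infty^2}{1+s^2}-1\Big),\qquad
\tan T(s)=\frac{2s(M_\infty^2-1-s^2)}{(\gamma-1)M_\infty^2+2+((\gamma+1)M_\infty^2+2)s^2}.
\]
The following facts are classical \cite{CF}. The function $\Sigma$ is smooth, even and strictly decreasing in $|s|$. There is an $s_\dt>0$ such that $T'>0$ on $[0,s_\dt)$ and $T'<0$ beyond $s_\dt$. The downstream Mach number increases with $|s|$ and equals one at some $s_\son>s_\dt$. Put $\theta_\dt=T(s_\dt)$ and $\theta_\son=T(s_\son)$. Throughout the paper,
\begin{equation}\label{range}
\theta_\son<\theta_w<\theta_\dt .
\end{equation}
Then $T(s)=\theta_w$ has two roots $s_\st<s_\dt<s_\wk<s_\son$. The corresponding states are $U_\st=(p_\st,\theta_w)$ and $U_\wk=(p_\wk,\theta_w)$, and the weak state has Mach number $M_\wk<1$.

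The body is symmetric about the $x$-axis and its nose is the origin. Its upper boundary is parametrized by $X=x+y\ge0$ and has inclination $\Theta(X)$. We assume that $\Theta$ is Lipschitz and that, for some $K\ge1$,
\begin{equation}\label{body}
\theta_\dt<\Theta(0)\le\frac\pi2,\qquad 0\le-\Theta'(X)\le\frac K{1+X},\qquad \lim_{X\to\infty}\Theta(X)=\theta_w .
\end{equation}
The nose is blunt when $\Theta(0)=\pi/2$. Hyperbolas and rounded wedges of angle $\theta_w$ satisfy \eqref{body}.

A \emph{subsonic bow shock} consists of an even function $f\in C^\infty(\R)$, whose graph does not meet the body, and a symmetric flow with the following properties. In $\{x<f(y)\}$ the flow is the incoming state. Between the shock and the body it is a smooth solution of \eqref{euler} with $\sup M<1$, smooth up to the shock and continuous up to the body. It satisfies the Rankine--Hugoniot and entropy conditions on the shock and the slip condition on the body. The number $d=-f(0)>0$ is the \emph{stand-off distance}. The bow shock is of \emph{weak type} if, behind the shock and in $y\geq0$,
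\begin{equation}\label{far}
(p,\theta)\to U_\wk\ \text{ uniformly as }|z|\to\infty,\qquad f'(y)\to s_\wk\ \text{ as }y\to+\infty .
\end{equation}
It is of \emph{strong type} if \eqref{far} holds with $U_\st$ and $s_\st$.

Our main results are the following.

\begin{theorem}\label{th1}
Let $\gamma>1$, $M_\infty>1$, $K\ge1$ and $\theta_1\in(\theta_\dt,\pi/2)$, and let $\theta_w$ satisfy \eqref{range}. There are $\e_0>0$ and $C$, depending only on these numbers and the incoming state, with the following property. If the body satisfies \eqref{body} and
\begin{equation}\label{slow}
\Theta(1)\ge\theta_1,\qquad -X\Theta'(X)\le\e\quad\text{for }X\ge1,
\end{equation}
with $0<\e\le\e_0$, then it has a subsonic bow shock of weak type. Moreover,
\begin{enumerate}
\item $p\ge p_\wk-C\e$ and $M\le M_\wk+C\e$ behind the shock;
\item $f''>0$ on $\R$, the nose is the only stagnation point, and both velocity components are nonnegative for $y\ge0$;
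\item the stand-off distance satisfies
\begin{equation}\label{law}
-C\e\le\Theta(d)-\theta_\dt\le C\e^{1/3}.
\end{equation}
\end{enumerate}
\end{theorem}

If \eqref{slow} is dropped, the construction can only be stopped by the sonic state.

\begin{theorem}\label{th2}
Assume \eqref{range} and \eqref{body}. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] The body has a subsonic bow shock of weak type, with property (2) of Theorem \ref{th1}.
\item[(b)] For every $M_1\in(M_\wk,1)$ the body has a subsonic bow shock of strong type behind which $\max M=M_1$.
\end{enumerate}
\end{theorem}

We add some comments on these results.

\begin{remark}
Condition \eqref{slow} bounds the curvature of the shoulder times the distance to the nose. It does not make the flow close to a constant state, since the gas comes to rest at the nose and may be turned there through a right angle. Any convex nose with $-\Theta'\le K/2$ and $\Theta\ge\theta_1$ on $[0,1]$ can be continued by $\Theta=\max\{\theta_w,\Theta(1)-\e\log X\}$. Another example is $\Theta=\theta_w+(\frac\pi2-\theta_w)(1+X)^{-\e}$.
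\end{remark}

\begin{remark}
The interval \eqref{range} is narrow, but it contains every angle for which the weak state is subsonic and distinct from the strong state. For $\theta_w<\theta_\son$ a flow with far field \eqref{far} has a supersonic region, and that problem is not solved here. Neither do we prove uniqueness.
\end{remark}

\begin{remark}
Estimate \eqref{law} agrees with the engineering rule of Busemann and Moeckel \cite{Bu,Mo}, according to which a bow shock is governed by the point of the body whose inclination is the detachment angle.
\end{remark}

\begin{remark}
The density and the speed have no uniform limits at infinity. Each streamline keeps the entropy it received at the shock, so the far field along the body is a shear flow with pressure $p_\wk$.
\end{remark}

The proof follows the scheme which Chen, Du, Xie and Xin \cite{CDXX}, building on \cite{XX}, used for subsonic flows past a wall. The transported quantity is written as a function of the stream function, which leaves an elliptic problem with memory. Approximate flows are estimated uniformly by comparison functions and a weighted Poincar\'e inequality, and stagnation is excluded. A parameter is then lowered to a critical value. Here the memory is produced by the unknown shock, and the parameter is the stand-off distance. The new point is what happens at the critical value. Approximate flows with the strong state at infinity have degree one when $d$ is large and do not exist when $d$ is small. If they stay subsonic, they can only be lost by leaving the strong state at points which recede to infinity. The limit of these escaping flows is the shock of weak type.

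Several tools come from elsewhere. Lagrangian coordinates for transonic shocks go back to S.~Chen \cite{Ch}, and maximum principles for the pressure and the flow angle were used in \cite{FLY}. Quasiconformal hodograph maps were used for subsonic flows by Bers \cite{Bers}, and barriers in cones are due to Miller \cite{Mi}.

The paper is arranged as follows. In Section \ref{secform} the problem is transferred to a fixed quadrant and the approximate flows are defined. Section \ref{secest} contains the uniform estimates. The critical stand-off distance is found in Section \ref{seccrit}. In Section \ref{seclim} we pass to the limit and identify the far field. The remaining properties are proved in Section \ref{secfine}. A linear problem is solved in the appendix.

\section{Reformulation of the Problem}\label{secform}

By symmetry we work in $y\ge0$. Fix $M_1\in(M_\wk,1)$, and let $s_1\in(s_\wk,s_\son)$ be the slope with downstream Mach number $M_1$. Put $s_c=(s_\st+s_\dt)/2$, so that $T(s_c)>\theta_w$. The set
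\[
\Gamma=\{(P(s),T(s)):|s|\le s_1\}
\]
is a smooth embedded arc. Its strong branch is the graph of the decreasing function $\Pi$ defined by $\Pi(T(s))=P(s)$ for $0\le s\le s_\dt$. Let $p_N=P(0)$ and $S_N=\Sigma(0)$. Unless stated otherwise, positive constants $c$, $C$, $\alpha$, $\kappa$ depend only on $\gamma$, the incoming state, $\theta_w$, $M_1$ and $K$.

Since $B=B_\infty$, the density and the speed are functions of $(p,S)$:
\begin{equation}\label{state}
\rho=(p/S)^{1/\gamma},\qquad q^2=2B_\infty-\frac{2\gamma}{\gamma-1}S^{1/\gamma}p^{1-1/\gamma}.
\end{equation}
They satisfy $\p_pq=-1/(\rho q)$ and $\p_p(\rho q)=-(1-M^2)/q$. Both $q$ and $M$ decrease in $p$ and in $S$. Define $p_0>p_N$ by $q(p_0,S_N)=0$, and put $\bar p=(p_N+p_0)/2$. For $\Sigma(s_1)\le S\le S_N$, the inequality $p<p_0$ implies $q>0$, and $M\le M_1$ implies $p\ge c$.

Let $\psi$ be the stream function, with $\nabla\psi=\rho q(-\sin\theta,\cos\theta)$ and $\psi=0$ on the axis and the body. On the shock $\psi=my$, where $m=\rho_\infty u_\infty$. The entropy is constant along streamlines, so
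\begin{equation}\label{memory}
S=S(\psi)=\Sigma(s(\psi)),\qquad s(\psi)=f'(\psi/m).
\end{equation}
Let $\p_\tau$ and $\p_n$ be the derivatives in the directions $(\cos\theta,\sin\theta)$ and $(-\sin\theta,\cos\theta)$. The remaining Euler equations form a system for $U=(p,\theta)$:
\begin{equation}\label{sys}
(1-M^2)\,\p_\tau p=\rho q^2\,\p_n\theta,\qquad \p_np=-\rho q^2\,\p_\tau\theta .
\end{equation}
We use the coordinates $\zeta=(\xi,\eta)$ given by
\begin{equation}\label{coord}
\xi=X-g(\psi),\qquad \eta=\psi,\qquad g(\eta)=-d+\frac1m\int_0^\eta(1+s).
\end{equation}
The region behind the shock becomes $D=\{\xi>0,\eta>0\}$. We call $\{\xi=0\}$ the shock and $\{\eta=0\}$ the wall, on which $X=\xi-d$. With $a=\cos\theta+\sin\theta$,
\begin{equation}\label{fields}
\p_\tau=a\,\p_\xi,\qquad \p_n=(\cos\theta-\sin\theta-\rho q\,g'(\eta))\,\p_\xi+\rho q\,\p_\eta .
\end{equation}
For a solution of \eqref{sys} one computes
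\begin{equation}\label{jac}
J:=p_\xi\theta_\eta-p_\eta\theta_\xi=\frac qa\Big((\p_\tau\theta)^2+\frac{(\p_n\theta)^2}{1-M^2}\Big).
\end{equation}

The system degenerates at the nose. We therefore replace the corner between the axis and the body by a short concave ramp. For $0<h\le1$ and $0\le t\le\pi/2$, set $\Theta_{h,t}=0$ for $X\le0$ and
\[
\Theta_{h,t}(X)=\min\big\{t,\ X/h,\ \max\{\theta_w,\Theta(X)-h\}\big\}\quad\text{for }X\ge0 .
\]
This function increases on a subinterval of $[0,2h]$ and is nonincreasing afterwards. It equals $\vartheta=\min\{t,\theta_w\}$ for large $X$. For $X\ge2h$ we have $\Theta_{h,t}\le\Theta$ and $|\Theta_{h,t}'|\le|\Theta'|$. We always assume $h\le c_0d$, with a small constant $c_0$ fixed in Lemma \ref{lemnose}. Let $\hat D=\overline D\cup\{\infty\}$.

\begin{definition}\label{defadm}
An \emph{admissible flow} with parameters $(h,t,d)$ is a map $U\in C(\hat D;\R^2)$ with $\nabla U\in L^2(D)$ such that
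\begin{enumerate}
\item $U(0,\eta)=(P(s(\eta)),T(s(\eta)))$ with $|s(\eta)|\le s_1$;
\item $\theta(\xi,0)=\Theta_{h,t}(\xi-d)$ and $U(\infty)=(\Pi(\vartheta),\vartheta)$;
\item with $S=\Sigma(s(\eta))$, one has $0<p<p_0$, $M\le M_1$ and $-\pi/8\le\theta\le5\pi/8$;
\item \eqref{sys} holds a.e.\ in $D$, with the vector fields \eqref{fields}.
\end{enumerate}
\end{definition}

Thus admissible flows have the \emph{strong} state at infinity. By \eqref{jac}, each of them satisfies $|\nabla U|^2\le K_1J$ for some $K_1$. On the set $\{p\le\bar p\}$ we have the uniform estimates
\begin{equation}\label{ell}
|\nabla U|^2\le CJ,\qquad (\theta_\eta,-\theta_\xi)=A_*\nabla p,\qquad |A_*|\le C,\qquad A_*v\cdot v\ge c|v|^2 .
\end{equation}

We use three standard facts about plane maps; see \cite[Section 12.1]{GT} and \cite[Section 5.5]{AIM}.

\smallskip\noindent
(Q1) If $W\in W^{1,2}(B_{2r};\R^2)$ and $|\nabla W|^2\le K_1\det\nabla W+K_2r^{-2}$, then
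\[
r^\alpha[W]_{C^\alpha(B_r)}\le C(\|\nabla W\|_{L^2}+K_2^{1/2}),
\]
where $\alpha$ and $C$ depend only on $K_1$. By reflection, this holds up to a straight boundary on which one component of $W$ vanishes.

\smallskip\noindent
(Q2) A nonconstant $W\in W^{1,2}_{\rm loc}$ with $|\nabla W|^2\le K_1\det\nabla W$ is a holomorphic function composed with an orientation preserving homeomorphism. Hence it is open. If $W$ is continuous on the closure of a Jordan domain $E$ and $w\notin W(\p E)$, then the number of preimages of $w$ in $E$ is at most the winding number $n_E(w)$ of $W|_{\p E}$ about $w$. In particular, $W(E)$ misses every open set in which $n_E$ is defined and nonpositive almost everywhere.

\smallskip\noindent
(Q3) Among concentric arcs with radii in $(r_1,r_2)$ there is one on which
\[
\Big(\int|\nabla W|\Big)^2\le \frac{2\pi\|\nabla W\|_{L^2}^2}{\log(r_2/r_1)} .
\]

Fix an orientation preserving diffeomorphism $\mathcal S$ of $\R^2$ which maps $\Gamma$ into the second coordinate axis. Applying (Q1) to $\mathcal S(U)$ gives H\"older estimates up to the shock.

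\begin{prop}\label{propphys}
An admissible flow with $s\ge0$ defines a smooth solution of \eqref{euler} in
\[
\O=\{x>f(y),\ y>b(x+y)\},\qquad f(y)=g(my)-y,\qquad b(X)=\int_0^X\frac{\sin\Theta_{h,t}}{\cos\Theta_{h,t}+\sin\Theta_{h,t}} .
\]
It is continuous on $\overline\O$ and satisfies the shock and slip conditions. Its stream function solves
\begin{equation}\label{stream}
L\psi:=\Delta\psi-\frac{\rho}{\gamma p}\,u_iu_j\,\p_{ij}\psi=\frac12\,\p_S(\rho^2q^2)\,S'(\psi).
\end{equation}
\end{prop}

\begin{proof}
Let $V=\mathcal S(U)$. The system expresses $\nabla V_2$ linearly through $\nabla V_1$. So $V_1$ solves an elliptic equation in divergence form and vanishes on the shock. The coefficients are smooth functions of $V(\xi,\eta)$ and $V(0,\eta)$, and they are H\"older continuous by (Q1). Repeated use of the Schauder estimates shows that $U$ is smooth in $\{\xi\ge0,\eta>0\}$.

The first equation in \eqref{sys} says exactly that the form
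\[
dy=\frac{\sin\theta}{a}\,dX+\frac{1}{\rho qa}\,d\psi
\]
is closed. Normalize $y=0$ at $\zeta=0$ and put $x=X-y$. For fixed $X$ the variable $\psi$ ranges over an interval, because $g'>0$, and $y$ increases with $\psi$. So $\zeta\mapsto z$ is one-to-one. On the wall $y=b(X)$. On the shock, the jump condition $\rho q(\cos\theta-s\sin\theta)=m$ gives $dy=d\psi/m$. Hence the image is $\O$, and $f'(y)=s(my)$.

The form above is equivalent to $d\psi=\rho q(\cos\theta\,dy-\sin\theta\,dx)$. This gives conservation of mass and identifies \eqref{fields} with the physical derivatives. The energy equation and the tangential momentum equation follow from \eqref{state} and \eqref{memory}. The normal momentum equation is the second equation in \eqref{sys}.

Finally, the diagonal entries of $D^2\psi$ in the frame $(\tau,n)$ are $-\rho q\,\p_\tau\theta$ and
\[
\p_n(\rho q)=(1-M^2)\rho q\,\p_\tau\theta+\rho q\,\p_S(\rho q)S'(\psi).
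\]
This gives \eqref{stream}.
\end{proof}

The eigenvalues of the coefficient matrix of $L$ are $1$ and $1-M^2\ge1-M_1^2$. So \eqref{stream}, unlike \eqref{sys}, stays uniformly elliptic near stagnation. We extend $\psi$ by $0$ below the wall and by $my$ ahead of the shock. Then $\psi$ and $\zeta(z)$ are Lipschitz with constant $C$.

\section{Uniform estimates for the approximate flows}\label{secest}

In this section $U$ is an admissible flow. Let $r=|\zeta-(d,0)|$, and let $\CC_r$ be the part in $\overline D$ of the circle of radius $r$ about $(d,0)$. One end of $\CC_r$ is the wall point $X=r$. The other end lies on the shock or on the part $X\le0$ of the wall.

\subsection{The image in the $(p,\theta)$-plane}

\begin{lemma}\label{lemhod}
If $t=0$, then $U\equiv(p_N,0)$. If $t>0$, the following hold.
\begin{enumerate}
\item[(i)] $0\le\theta\le t$, and $U$ is one-to-one in $D$. Moreover $\int_{\{p\le\bar p\}}|\nabla U|^2\le C$.
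\item[(ii)] $p\ge\Pi(\theta)$ wherever $\theta<\theta_w$. Hence $p\ge p_N$ on the wall for $X\le0$, and $0\le s\le s_\wk$. If $t\le\theta_w$, then $p\ge p_\st$ and $s\le s_\st$.
\item[(iii)] The maximum of $p$ is attained at a wall point with $0\le X\le2h$.
\item[(iv)] If $X_0\ge2h$ and $p\ge p_N$ on the wall for $X\le X_0$, then $\theta\le\Theta(X_0)$ on the shock.
\end{enumerate}
\end{lemma}

\begin{proof}
The boundary of $D$ runs along the wall from $0$ to $\infty$ and back along the shock. Apart from countably many levels, $\Theta_{h,t}$ takes each value in $(0,\vartheta)$ once, while increasing. It takes each value in $(\vartheta,\max\Theta_{h,t})$ twice, once increasing and once decreasing. So $U(\p D)$ has measure zero. The image of the shock is a path in $\Gamma$. It is homotopic in $\Gamma$ to the monotone path along the strong branch from $U(\infty)$ to $(p_N,0)$.

For $w=(\hat p,\hat\theta)$, count signed crossings of the ray $\{p>\hat p,\ \theta=\hat\theta\}$. For almost every $w$ this gives
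\begin{equation}\label{wind}
n_D(w)=\chi_\uparrow(w)-\chi_\downarrow(w)-\mathbf 1_{\{0<\hat\theta<\vartheta,\ \hat p<\Pi(\hat\theta)\}}.
\end{equation}
Here $\chi_\uparrow(w)$ is $1$ if the image of the increasing part of the wall meets the ray, and $0$ otherwise. The function $\chi_\downarrow$ is defined in the same way by the decreasing part.

If $t=0$, then $n_D=0$ a.e., and $U$ is constant by (Q2). Let $t>0$. Then $n_D\le1$, and $n_D=0$ outside $0<\hat\theta<t$. Since $U$ is open, it is one-to-one, and $\int_EJ=|U(E)|\le C$ for every measurable $E\subset D$. With \eqref{ell} this proves (i).

Next, $n_D\le0$ a.e.\ in each of the open sets
\[
\{0<\hat\theta<\theta_w,\ \hat p<\Pi(\hat\theta)\},\qquad \Big\{\hat p>\max_{0\le X\le2h}p\Big\},\qquad \{\hat\theta>\Theta(X_0),\ \hat p<p_N\}.
\]
For the last set, note that a level $\hat\theta>\Theta(X_0)$ can be crossed downwards only at some $X<X_0$, where $p\ge p_N$. By (Q2), $U(D)$ misses these sets. This gives (iii), (iv) and the first statement of (ii). A shock point with $s>s_\wk$ would have $\theta<\theta_w$ and $p<\Pi(\theta)$, and one with $s<0$ would have $\theta<0$. If $t\le\theta_w$, then $\theta<\theta_w$ in $D$, so $p\ge\Pi(\theta)\geq p_\st$ everywhere.
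\end{proof}

In particular, Proposition \ref{propphys} applies to every admissible flow. We also record an identity. If $w\in W^{1,2}(D)$ is continuous, has bounded support and vanishes on the shock, then Stokes' formula gives
\begin{equation}\label{stokes}
\int_D(w_\xi\theta_\eta-w_\eta\theta_\xi)=\int_{\{\eta=0\}}w\,\Theta_{h,t}'\,dX .
\end{equation}

\subsection{Estimates near the shock and at infinity}

\begin{lemma}\label{lemshock}
\begin{enumerate}
\item[(i)] $p\le\bar p$ in $\{\xi\le cd\}$ and in $\{r\ge Cd\}$.
\item[(ii)] For $R\ge Cd$, the $C^\alpha$ seminorm of $U$ in $\{R\le r\le2R\}$ is at most $CR^{-\alpha}$.
\item[(iii)] The symmetric extension of the flow is smooth within distance $cd$ of the shock. There $|\nabla^k_zU|\le C_kd^{-k}$, and $|f^{(k+1)}|\le C_kd^{-k}$. In particular,
\begin{equation}\label{Sprime}
0\le s(\eta)\le C\eta/d,\qquad |S'(\psi)|\le C\min\{\psi/d^2,\,1/d\}.
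\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $k=(p_N+\bar p)/2$. Let $E$ be a part of $D$ cut off by an arc on which $p\le k$, and suppose that $\Theta_{h,t}'\le0$ on the wall of $E$. We use \eqref{stokes} with $w=(p-k)_+\mathbf 1_E$, which is allowed because $p\le p_N$ on the shock and at infinity. This gives $\int_{E\cap\{p>k\}}J\le0$. Hence $p\le k$ in $E$.

The function $\min\{p,\bar p\}$ has Dirichlet integral at most $C$, and it is at most $p_N$ on the shock. By (Q3), around each shock point there is an arc with radius in $(cd,d/2)$ on which $p\le k$. Likewise $p\le k$ on some $\CC_r$ with $d<r<Cd$. Take for $E$ the inside of the former arcs and the outside of the latter.

(ii) By (i), \eqref{ell} holds in this region. Apply (Q1) on discs of radius $cR$. In the interior use $U$, and at the shock use $\mathcal S(U)$. At the wall use $(p,\theta-\Theta_{h,t}(\xi-d))$, noting that $|\Theta_{h,t}'|\le C/R$ there.

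(iii) In $\{\xi\le cd\}$ we have $\theta=0$ on the wall. Reflect $p$ evenly and $\theta$ oddly in $\eta$. The reflected map still sends the shock into $\Gamma$. So (Q1), applied to $\mathcal S(U)$, bounds its $C^\alpha$ seminorm by $Cd^{-\alpha}$ in a thinner strip.

The function $\xi(z)$ is Lipschitz, vanishes on the shock, and is at least $d$ on the part $X\ge0$ of the wall. So the image of the strip contains all points of $\O$ within distance $cd$ of the shock, and these points stay away from the body.

In the physical plane the system \eqref{sys} is invariant under $(y,\theta,\psi)\to(-y,-\theta,-\psi)$. Scale to $d=1$. Suppose that $U$ is bounded in $C^{k,\alpha}$ near the entire symmetric shock. Then $f'$ is bounded in $C^{k,\alpha}$, and so are $S(\psi)$ and the coefficients of \eqref{sys}. The Schauder estimates for the first component of $\mathcal S(U)$, together with the system, bound $U$ in $C^{k+1,\alpha}$ in a smaller neighbourhood. Induction gives the derivative bounds. Finally, \eqref{Sprime} follows from \eqref{memory}, $f'(0)=0$ and $\Sigma'(0)=0$.
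\end{proof}

\subsection{Estimates for the stream function}

By \eqref{stream} and \eqref{Sprime},
\begin{equation}\label{Lpsi}
|L\psi|\le C/d,\qquad |L\psi|\le C\psi/d^2\qquad\text{in }\O .
\end{equation}
On the shock $-d\le x\le-d+s_1y$, so the shock does not meet the disc $\{|z|\le cd\}$.

\begin{lemma}\label{lemnose}
Let $t\ge\theta_w$. There is a $\kappa\in(0,1)$ such that
\begin{equation}\label{nose}
|\nabla\psi(z)|\le C\Big(\frac{|z|+h}{d}\Big)^\kappa\qquad\text{for }z\in\overline\O,\ |z|\le cd .
\end{equation}
Consequently there is a $c_1\in(0,1)$ such that, if $c_0\le c_1/2$, then $p\ge p_N$ on the wall for $X\le c_1d$.
\end{lemma}

\begin{proof}
Let $z_h=(2h,0)$, $l_1=y$ and $l_2=y\cos\theta_w-(x-2h)\sin\theta_w$. Since $\Theta_{h,t}\ge\theta_w$ for $X\ge2h$, both $l_1$ and $l_2$ are positive in $\O$. In the coordinates $(l_1,l_2)$ the coefficients of $L$ satisfy $|a_{12}|\le(1-\nu)\sqrt{a_{11}a_{22}}$ with a constant $\nu\in(0,1)$. Choose $\beta=(1+\kappa)/2$ in $(\frac12,\frac1{2-\nu})$, and let $v=(l_1l_2)^\beta$. Then
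\[
Lv\le\beta\big(\beta(2-\nu)-1\big)\Big(\frac{a_{11}}{l_1^2}+\frac{a_{22}}{l_2^2}\Big)v\le-c(l_1l_2)^{\beta-1}\le-c|z-z_h|^{\kappa-1}.
\]

Consider a disc of radius $cd$ about $z_h$ which misses the shock. In this disc $\psi$ is Lipschitz and vanishes on both lines $l_i=0$. Hence $\psi\le C\min\{l_1,l_2\}\le Cd^{-\kappa}v$ on its boundary circle. By \eqref{Lpsi} and the maximum principle,
\[
0\le\psi\le Cd^{-\kappa}v\le Cd^{-\kappa}(|z|+h)^{1+\kappa}
\]
in the part of $\O$ inside the disc.

Put $\varrho=|z|+h$. We have $b''\ge-K/(|X|+h)$, because the ramp is concave as seen from the fluid. So each wall point within distance $c\varrho$ of $z$ has an exterior tangent disc of radius $c\varrho$. The exterior sphere barrier \cite[Section 14.1]{GT} gives $\psi\le C(\varrho/d)^\kappa\operatorname{dist}(\cdot,\p\O)$ near $z$. The interior gradient estimate \cite[Theorem 12.4]{GT} then yields \eqref{nose}.

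On the wall $S=S_N$, so $p\ge p_N$ wherever $q$ is small enough. For $X\le0$ use Lemma \ref{lemhod}(ii).
\end{proof}

\begin{lemma}\label{lemstag}
Given $h$ and $0<d_1<d_0$, there is a $p_+\in(p_N,p_0)$ such that $p<p_+$ for all admissible flows with $0\le t\le\pi/2$ and $d_1\le d\le d_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemhod}(iii), it suffices to bound $|\nabla\psi|$ from below at the wall points with $0\le X\le2h$. The wall has curvature at most $C/h$, so these points have interior tangent discs of radius $ch$.

Let $y_1$ be a small fixed multiple of $d$. The function $\psi$ is Lipschitz and equals $my_1$ at the shock point of height $y_1$. So $\psi\ge my_1/2$ on a disc in $\O$ of radius $cy_1$ next to this point. Join this disc to the tangent disc by a chain of discs in $\O$, going first horizontally to $(-y_1,y_1)$ and then within $\{|z|\le cd\}$. The number and the radii of these discs are controlled by $h$, $d_1$ and $d_0$.

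By \eqref{Lpsi}, $\psi\geq0$ solves $L\psi=F\psi$ with $|F|\le Cd^{-2}$. The Harnack inequality \cite[Section 9.8]{GT} bounds $\psi$ from below on the concentric half of the tangent disc. The barrier in Hopf's lemma then bounds the normal derivative from below.
\end{proof}

\subsection{A lower bound for the pressure}

The next estimate keeps the flows subsonic. For $R>0$ define
\[
\Lambda(R)^2=\sup_{r\ge R}\int_r^{2r}X\,\Theta'(X)^2\,dX .
\]

\begin{prop}\label{proppress}
If $t\ge\theta_w$, then $p\ge p_\wk-C\Lambda(c_1d)$ and $M\le M_\wk+C\Lambda(c_1d)$.
\end{prop}

\begin{proof}
Write $\Lambda=\Lambda(c_1d)$ and $\varphi=(p_\wk-p)_+$. By Lemmas \ref{lemhod}(ii) and \ref{lemnose}, $\varphi$ vanishes on the shock and on the wall for $X\le c_1d$. It has bounded support, since $p(\infty)=p_\st>p_\wk$. On its support \eqref{ell} holds. Let $G=|\Theta'|\mathbf 1_{\{X\ge c_1d\}}$. For nonnegative test functions $w$ which vanish where $\varphi$ does, \eqref{stokes} gives
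\begin{equation}\label{sub}
\int_DA_*\nabla\varphi\cdot\nabla w\le\int_{\{\eta=0\}}wG\,dX .
\end{equation}

Step 1. Let $e(r)=\int_{\CC_r}|\nabla\varphi|^2$. Since $\varphi$ vanishes at one end of each arc,
\begin{equation}\label{poin}
\sup_{\CC_r}\varphi^2\le\pi r\,e(r)\qquad\text{for a.e. }r .
\end{equation}
Fix $r_0>0$ and let $\omega=\min\{r/r_0,r_0/r\}^\sigma$ with $\sigma>0$, so that $|\nabla\omega|\le\sigma\omega/r$. Taking $w=\omega\varphi$ in \eqref{sub} and using \eqref{poin}, we get
\[
c\int_0^\infty\omega e\,dr\le C\sigma\int_0^\infty\omega e\,dr+\Big(\int_0^\infty\omega e\,dr\Big)^{1/2}\Big(\pi\int_0^\infty\omega\,rG(r)^2dr\Big)^{1/2}.
\]
Fix $\sigma$ so small that the first term on the right is absorbed. Summing over dyadic intervals gives $\int\omega rG^2\le C\Lambda^2$, and hence $\int\omega e\le C\Lambda^2$. By \eqref{poin}, there are $r_1\in(r_0/2,r_0)$ and $r_2\in(r_0,2r_0)$ such that $\varphi\le k_0:=C\Lambda$ on $\CC_{r_1}\cup\CC_{r_2}$.

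Step 2. For $k\ge k_0$, let $w=(\varphi-k)_+$ between these arcs and $w=0$ elsewhere. Let $A(k)=|\{w>0\}|$. The Sobolev inequality gives $\|w\|_2\le C\|\nabla w\|_1\le CA(k)^{1/2}\|\nabla w\|_2$. Therefore
\[
\int_{\{\eta=0\}}w^2\le2\|w\|_2\|\nabla w\|_2\le CA(k)^{1/2}\|\nabla w\|_2^2 .
\]
Since $\|G\|_{L^2(r_1,r_2)}\le C\Lambda r_0^{-1/2}$, \eqref{sub} yields $\|\nabla w\|_2\le C\Lambda r_0^{-1/2}A(k)^{1/4}$. For $k'>k$ it follows that
\[
(k'-k)A(k')\le\|w\|_1\le CA(k)\|\nabla w\|_2\le C\Lambda r_0^{-1/2}A(k)^{5/4}.
\]
As $A(k_0)\le Cr_0^2$, Stampacchia's iteration lemma \cite[Chapter II, Lemma B.1]{KS} gives $\varphi\le C\Lambda$ between the arcs.

Since $r_0$ is arbitrary, the bound for $p$ follows. The bound for $M$ follows from it, because $S\ge\Sigma(s_\wk)$ and $M$ decreases in $p$ and $S$.
\end{proof}

\subsection{Bounds for the stand-off distance}

\begin{lemma}\label{lemdist}
\begin{enumerate}
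\item[(i)] Let $t=\pi/2$ and $h\le\delta\le1$. If $\Theta(\ell)\ge\theta_\dt+2\delta$, then $d\ge\ell\exp(-C_*\delta^{-2})$, with a uniform constant $C_*$.
\item[(ii)] There is a $d_0$, depending on the body and $M_1$ but not on $h$ or $t$, such that $s<s_c$ and $\sup M<M_1$ whenever $d\ge d_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $d<r<\ell$. The arc $\CC_r$ joins the shock, where $\theta\le\theta_\dt$ and $p\le p_N$, to a wall point where $\theta\ge\theta_\dt+\delta$. Either $p\le\bar p$ on the whole arc, or $p$ rises from at most $p_N$ to $\bar p$. In both cases $\int_{\CC_r\cap\{p\le\bar p\}}|\nabla U|\ge c\delta$ for a.e.\ $r$. By the Schwarz inequality and Lemma \ref{lemhod}(i), $\delta^2\log(\ell/d)\le C$.

(ii) For $t\le\theta_w$ this follows from Lemma \ref{lemhod}(ii). Let $t>\theta_w$. Lemmas \ref{lemhod}(iv) and \ref{lemnose} give
\begin{equation}\label{shockangle}
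\theta\le\Theta(c_1d)\quad\text{on the shock}.
\end{equation}
For large $d$ the right side is less than $T(s_c)$. Since $s$ is continuous and $s(0)=0$, we get $s<s_c$. Moreover $\Lambda(R)^2\le K(\Theta(R)-\theta_w)\to0$ as $R\to\infty$. So Proposition \ref{proppress} gives $\sup M<M_1$ for large $d$.
\end{proof}

Since $\Theta(0)>\theta_\dt$, part (i) provides a $d_1\in(0,d_0)$ such that, for all small $h$, there is no admissible flow with $t=\pi/2$ and $d=d_1$.

\section{Existence of a critical stand-off distance}\label{seccrit}

\begin{prop}\label{propcrit}
For every sufficiently small $h$ there is an admissible flow with $t=\pi/2$ and $d\in[d_1,d_0]$ such that either
\begin{enumerate}
\item[(A)] $s(\eta)=s_c$ for some $\eta\ge1/h$, or
\item[(B)] $M=M_1$ at some point of $\overline D$.
\end{enumerate}
\end{prop}

\begin{proof}
Step 1. Linearization of the boundary conditions. Near $\zeta=0$ and $\zeta=\infty$ we regard the polar as a graph over $\theta$. In between we regard it as a graph over $\theta-\lambda p$, which remains possible past the detachment point.

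Since $T'(0)>0$ and $P'<0$ for $s>0$, there are $\lambda>0$ and $s_0\in(0,s_c)$ such that $T'-\lambda P'>0$ on $[-s_0,s_1]$ and $T'>0$ on $[-s_0,s_c]$. Choose smooth functions $\tilde P$, $T_0$, $T_1$ on $\R$ with bounded first derivatives such that
\begin{gather*}
\tilde P=P\ \text{ and }\ T_1=T\ \text{ on }[-s_0,s_1],\qquad T_0=T\ \text{ on }[-s_0,s_c],\\
T_0'\ge c,\qquad T_1'-\lambda\tilde P'\ge c\qquad\text{on }\R.
\end{gather*}
For $\mu\in[0,1]$ define
\[
\KK_\mu(V)=\big(\tilde P(V_2)+V_1,\ (1-\mu)T_0(V_2)+\mu T_1(V_2)+\mu\lambda V_1\big).
\]
If $(p,\theta)=\KK_\mu(V)$, then $\theta-\mu\lambda p=(1-\mu)T_0(V_2)+\mu(T_1-\lambda\tilde P)(V_2)$. So $\KK_\mu$ is a diffeomorphism of $\R^2$ with Jacobian at least $c$.

Let $\mu(\zeta)\in[0,1]$ be smooth, with compact support in $\overline D\cap\{\eta>0\}$, and equal to $1$ on $\{0\}\times[h,1/h]$. To each $V\in C(\hat D;\R^2)$ we associate
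\[
U(\zeta)=\KK_{\mu(\zeta)}(V(\zeta)),\qquad s(\eta)=V_2(0,\eta),\qquad S=\Sigma(s(\eta)).
\]
With $p_+$ from Lemma \ref{lemstag}, let $\OO$ be the bounded open set of those $V$ for which
\begin{equation}\label{open}
\begin{gathered}
0<p<p_+,\qquad -\tfrac\pi8<\theta<\tfrac{5\pi}8,\qquad \sup M<M_1,\qquad -s_0<s<s_1,\\
s(\eta)<s_c\quad\text{for }\eta\in[0,h]\cup[1/h,\infty].
\end{gathered}
\end{equation}

Step 2. The compact map. Let $V\in\overline\OO$, and freeze the coefficients of \eqref{sys} at $V$. At each point the system defines a two dimensional space of matrices $Z=\nabla U$. On this space $\det Z\ge c_h|Z|^2$ by \eqref{jac}, with $c_h>0$ independent of $V$. The same is true of its image under left multiplication by $(D_V\KK_\mu)^{-1}$. On such a space the second row of a matrix determines the first. Since
\[
\nabla U=D_V\KK_\mu\,\nabla V+\p_\mu\KK_\mu\otimes\nabla\mu,
\]
the system takes the form
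\[
\nabla V_1=(A\nabla V_2+\mathbf k)^\perp,\qquad (v_1,v_2)^\perp=(v_2,-v_1).
\]
Here $A=A[V]$ is bounded and uniformly positive definite, and $\mathbf k=\mathbf k[V]$ is bounded and vanishes where $\nabla\mu=0$. Both depend continuously on $V$ in the sup norm.

Define $\mathcal T_{t,d}(V)$ to be the solution $W$, given by Lemma \ref{lemlin}, of
\[
\nabla W_1=(A[V]\nabla W_2+\mathbf k[V])^\perp,\qquad W_1(0,\eta)=0,\qquad W_2(\xi,0)=T_0^{-1}(\Theta_{h,t}(\xi-d)).
\]
By that lemma, $\mathcal T$ is continuous and compact on $[0,\frac\pi2]\times[d_1,d_0]\times\overline\OO$.

Every fixed point in $\overline\OO$ is an admissible flow. Indeed, on the shock $V_1=0$, and $s\le s_c$ wherever $\mu<1$, so $U=(P(s),T(s))$. On the wall $\mu=0$, so $\theta=\Theta_{h,t}$. At infinity $V=(0,T_0^{-1}(\vartheta))$, which is the strong state.

Step 3. The degree at $t=0$. By Lemma \ref{lemhod}, the only fixed point of $\mathcal T_{0,d_0}$ is $V=0$. Restrict the map to a small ball about $0$, and replace $\mu$ by $\nu\mu$ with $0\le\nu\le1$. In this ball $T_0(V_2)=T_1(V_2)=T(V_2)$. So all fixed points are still admissible flows with $t=0$, and they vanish. For $\nu=0$ we have $\mathbf k=0$, and the map is identically zero. Hence the Leray--Schauder degree of $I-\mathcal T_{0,d_0}$ on $\OO$ is $1$.

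Step 4. Continuation. First increase $t$ from $0$ to $\pi/2$ with $d=d_0$, and then decrease $d$ to $d_1$. At the end of this path there is no fixed point. By homotopy invariance, for some parameter on the path there is a fixed point on $\p\OO$. One of the inequalities in \eqref{open} is then an equality.

Lemmas \ref{lemhod} and \ref{lemstag} give $p<p_+$, $0\le\theta\le\pi/2$ and $0\le s\le s_\wk$. For small $h$, \eqref{Sprime} gives $s<s_c$ on $[0,h]$. At infinity we have $s\le s_\st$ and $\limsup M\le M_\wk$. So (A) or (B) holds. By Lemma \ref{lemdist}(ii) this is impossible when $d=d_0$. Hence $t=\pi/2$.
\end{proof}

\section{Limit of the approximate flows}\label{seclim}

Let $U_j$ be flows given by Proposition \ref{propcrit} with $h_j\to0$. We may assume that $d_j\to d\in[d_1,d_0]$ and that the same alternative holds for all $j$.

\begin{prop}\label{proplim}
A subsequence converges to a subsonic bow shock for the given body, with stand-off distance $d$ and $M\le M_1$. Either it is of weak type, or it is of strong type and $\max M=M_1$.
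\end{prop}

\begin{proof}
Step 1. Compactness. By Lemma \ref{lemshock}(iii), along a subsequence $f_j\to f$ and $S_j\to S$ in $C^\infty_{\rm loc}$, and the flows converge smoothly near the shock. The shocks stay at distance at least $cd$ from the body. Away from the origin, the walls converge locally in $C^1$, with bounded curvature, to the axis and the boundary of the body.

The functions $\psi_j$ are uniformly Lipschitz, vanish on the walls and satisfy $|L_j\psi_j|\le C/d_1$. By \cite[Theorems 9.31 and 12.4]{GT}, they are locally bounded in $C^{1,\alpha}$ up to the wall, away from the origin. Where $M\le M_1$, Bernoulli's law determines $\rho$, and hence the whole state, as a smooth function of $(\nabla\psi,S)$. So the Schauder estimates for \eqref{stream} bound all derivatives in the interior. By odd reflection they do so also across the axis ahead of the nose.

The limit is therefore a smooth solution of \eqref{euler} with $M\le M_1$, which satisfies the shock and slip conditions. By \eqref{nose} it is continuous at the nose, with $q=0$ there, and $q_j$ is uniformly small near the nose for large $j$.

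Step 2. The far field. By Lemma \ref{lemshock}, we may also assume that $U_j\to U$ locally uniformly in $\overline D\cap\{r\ge Cd\}$. The limit has finite Dirichlet integral there and inherits the H\"older bounds. The maps $\zeta_j(z)$ converge, and
\[
c|z|-Cd\le r(\zeta_j(z))\le C|z|\qquad\text{in }\O_j .
\]
So $U$ represents the limit flow for large $|z|$.

Let $W$ be $U$ or $U_j$, and let $R\ge Cd$ and $0<\sigma<1$. Combining (Q3) on $(R,(1+\sigma)R)$ with the H\"older bound gives
\begin{equation}\label{osc}
\operatorname*{osc}_{\CC_R}W\le C\sigma^\alpha+C\Big(\frac1\sigma\int_{\{R<r<2R\}}|\nabla W|^2\Big)^{1/2}.
\end{equation}
Hence the oscillation of $U$ on $\CC_R$ tends to $0$ as $R\to\infty$. At one end of $\CC_R$ we have $U\in\Gamma$, and at the other end $\theta=\Theta(R)\to\theta_w$. Since $\Gamma\cap\{\theta=\theta_w\}=\{U_\st,U_\wk\}$ and $U$ is continuous, $U$ tends uniformly to one of these two states. So the limit is of weak or of strong type.

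Step 3. The strong state traps the flow. Suppose that the limit is of strong type, and let $\delta>0$ be small. Choose $R$ so large that $\Theta(R)\le\theta_w+\delta$ and $U(\CC_R)\subset B_{\delta/2}(U_\st)$. Then $U_j(\CC_R)\subset B_\delta(U_\st)$ for large $j$.

Consider $E=D\cap\{r>R\}$ and the strip $\mathcal Z=\{|\theta-\theta_w|\le\delta\}$. The map $U_j$ sends $\CC_R$ and the wall of $E$ into $\mathcal Z$. It sends the shock of $E$ to a path in $\Gamma$ with both ends in $B_\delta(U_\st)$. This path is homotopic in $\Gamma$ to a path in $\mathcal Z$. So $n_E=0$ outside $\mathcal Z\cup\Gamma$, and (Q2) gives $U_j(\overline E)\subset\mathcal Z$.

By continuity, $|s_j-s_\st|\le C\delta$ on the shock of $E$. Since $U_j$ is one-to-one,
\[
\int_E|\nabla U_j|^2\le C|U_j(E)|\le C\delta .
\]
Now \eqref{osc} with $\sigma=\delta^{1/2}$ shows that $|U_j-U_\st|\le C(\delta^{\alpha/2}+\delta^{1/4})$ in $E$. Fix $\delta$ small. Then, for all large $j$, we have $s_j<s_c$ on the shock of $E$. We also have $p_j\ge p_\wk$, and therefore $M_j\le M_\wk$, in $\overline E$.

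This excludes (A), because $1/h_j\to\infty$. So (B) holds, and the points where $M_j=M_1$ remain bounded. By \eqref{nose} they stay away from the nose. Step 1 then gives $\max M=M_1$ for the limit.
\end{proof}

\section{Fine properties of the bow shocks}\label{secfine}

\subsection{Convexity of the shock and absence of stagnation}

\begin{prop}\label{propconv}
If the limit in Proposition \ref{proplim} is of weak type, then it has property (2) of Theorem \ref{th1}.
\end{prop}

\begin{proof}
We first show that near the shock the limit takes no value in the inside of the polar,
\[
\mathcal I=\{(P(s),\theta):0<s<s_1,\ |\theta|<T(s)\}.
\]
By symmetry we consider $\theta\ge0$. Points of $\mathcal I$ with $\theta<\theta_w$ have $p<\Pi(\theta)$, so Lemma \ref{lemhod}(ii) excludes them. The other points have $p>p_\wk$.

Given a small $\delta>0$, take $R$ large. Then $U_j(\CC_R)\subset B_\delta(U_\wk)$ for large $j$. Let $E=D\cap\{r<R\}$, and let $w=(\hat p,\hat\theta)\in\mathcal I$ with $\hat\theta>0$ and $\hat p>p_\wk+\delta$. The ray used in \eqref{wind} misses $U_j(\CC_R)$. The wall crosses it upwards at most once. The image of the shock is homotopic in $\Gamma$ to the monotone path from a point near $U_\wk$ to $(p_N,0)$. That path crosses the ray exactly once, downwards, on the strong branch. So $n_E(w)\le0$ for almost all such $w$, and $U_j(E)$ misses this part of $\mathcal I$. Letting $j\to\infty$ and then $\delta\to0$ proves the claim.

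Now fix a point of the symmetric shock, and let $V=\mathcal S(p,\theta)$. Since $|f'|\le s_\wk<s_1$, the claim shows that $V_1$ has one sign near this point. It vanishes on the shock and solves a linear elliptic equation with smooth coefficients and no zeroth order term. By Hopf's lemma there are two cases.

In the first case $V_1\equiv0$ nearby. Then $V$ is locally constant, and $f''=0$ near the point. In the second case $\nabla V_1\ne0$ at the point. Then $\det\nabla V>0$, so the tangential derivative of $V_2$ does not vanish, and $f''\ne0$.

Thus $\{f''=0\}$ is both open and closed. Since $f'(0)=0$ and $f'(+\infty)=s_\wk>0$, we conclude that $f''>0$ on $\R$.

The bounds $0\le\theta_j\le\pi/2$ give the signs of the velocity components. By \eqref{Lpsi} and the strong maximum principle, $\psi>0$ in $\O$. Hence $S=\Sigma(f'(\psi/m))<S_N$ there. Since $p\le p_0$, \eqref{state} gives $q>0$ in $\O$. On the shock $q>0$ by the jump conditions. On the body and the axis, away from the nose, Hopf's lemma for $\psi$ gives $q>0$.
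\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Apply Proposition \ref{proplim} for each $M_1\in(M_\wk,1)$. If one of the limits is of weak type, then (a) holds by Proposition \ref{propconv}. Otherwise (b) holds.
\end{proof}

\subsection{Slowly bending bodies}

\begin{proof}[Proof of Theorem \ref{th1}]
Take $M_1=(1+M_\wk)/2$, and let $U_j$ be the flows of Section \ref{seclim}. Put $\delta=(\theta_1-\theta_\dt)/4$ and $\ell=\exp(2\delta/\e)$. By \eqref{slow}, $\Theta(\ell)\ge\theta_\dt+2\delta$. Lemma \ref{lemdist}(i) gives
\[
d_j\ge\exp(2\delta/\e-C_*\delta^{-2})\ge1/c_1
\]
for large $j$, provided that $\e_0$ is small. Hence $\Lambda(c_1d_j)\le\e$. Proposition \ref{proppress} yields
\[
p_j\ge p_\wk-C\e,\qquad M_j\le M_\wk+C\e .
\]
The constant $C$ does not depend on $\e$, so we may decrease $\e_0$ until $M_\wk+C\e_0<M_1$. By Proposition \ref{proplim}, the limit is then of weak type, and it satisfies (1). Property (2) is Proposition \ref{propconv}.

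It remains to prove \eqref{law}. Since $f'$ tends to $s_\wk>s_\dt$, for large $j$ the function $s_j$ takes the value $s_\dt$. By \eqref{shockangle}, $\Theta(c_1d_j)\ge\theta_\dt$. As $c_1d\ge1$, \eqref{slow} gives
\[
\Theta(d)\ge\theta_\dt-\e\log(1/c_1).
\]
For the upper bound take $\delta=\e^{1/3}$ and $\ell=d_j\exp(2C_*\delta^{-2})$. Lemma \ref{lemdist}(i) forces $\Theta(\ell)<\theta_\dt+2\delta$ for large $j$. Therefore
\[
\Theta(d_j)\le\Theta(\ell)+\e\log(\ell/d_j)\le\theta_\dt+(2+2C_*)\e^{1/3}.
\]
Letting $j\to\infty$ completes the proof.
\end{proof}

\appendix

\section{A linear problem in the quadrant}

\begin{lemma}\label{lemlin}
Let $N\ge1$. Let $A$ be a measurable matrix field on $D$ with $|A|\le N$ and $Av\cdot v\ge|v|^2/N$. Let $\mathbf k$ satisfy $|\mathbf k|\le N$ and vanish for $|\zeta|\ge N$. Let $\phi$ satisfy $|\phi|+|\phi'|\le N$ on $[0,\infty)$ and be constant on $[N,\infty)$. Then
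\[
\nabla W_1=(A\nabla W_2+\mathbf k)^\perp\ \text{ in }D,\qquad W_1(0,\eta)=0,\qquad W_2(\xi,0)=\phi(\xi)
\]
has a unique solution with $\nabla W\in L^2(D)$. For fixed $N$ these solutions form a relatively compact subset of $C(\hat D;\R^2)$. They depend continuously on $(A,\mathbf k,\phi)$ in the sup norm.
\end{lemma}

\begin{proof}
Let $H$ be the space of functions $v$ with $\nabla v\in L^2(D)$ and $v(\xi,0)=0$. The Poincar\'e inequality on circular arcs gives $\int v^2|\zeta|^{-2}\le C\int|\nabla v|^2$. So $H$ is a Hilbert space with the norm $\|\nabla v\|_2$, and functions of bounded support are dense in it.

Put $\Phi=\phi(\infty)+(\phi(\xi)-\phi(\infty))(1-\eta)_+$. By the Lax--Milgram theorem there is a unique $W_2\in\Phi+H$ such that
\[
\int_D(A\nabla W_2+\mathbf k)\cdot\nabla v=0\qquad\text{for all }v\in H .
\]
This identity says that $A\nabla W_2+\mathbf k$ is divergence free and has zero normal component on $\{\xi=0\}$. Equivalently, $(A\nabla W_2+\mathbf k)^\perp$ is the gradient of a function $W_1$ which vanishes on $\{\xi=0\}$. This proves existence and uniqueness, together with $\|\nabla W\|_2\le C(N)$.

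Reflect $\tilde W=(W_1,W_2-\Phi)$ across both axes. The result is defined on $\R^2$, has Dirichlet integral at most $C(N)$, and satisfies
\[
|\nabla\tilde W|^2\le C(N)\big(\det\nabla\tilde W+\mathbf 1_{\{|\zeta|\le2N\}}\big).
\]
By (Q1) it is locally H\"older continuous, with bounds depending only on $N$. The inversion $\zeta\mapsto1/\zeta$ of the complex plane preserves the Dirichlet integral and the homogeneous inequality. A point is removable for functions with finite Dirichlet integral. So (Q1) also gives a uniform modulus of continuity at infinity.

Each component of $\tilde W$ vanishes on an axis, so $\tilde W$ is uniformly bounded. Compactness follows from the Arzel\`a--Ascoli theorem. Continuous dependence follows from compactness, weak convergence of the gradients, and uniqueness.
\end{proof}

\end{document}
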